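\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cO}{\mathcal O}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\AV}{\operatorname{AV}}
\newcommand{\inn}{\mathrm{in}}

\begin{document}
\title[The Howe correspondence for real unitary groups]{Which representations of $U(p,q)$ have a theta lift, and what is it? The Howe correspondence for real unitary groups by translation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the local theta correspondence for the dual pairs $(U(p,q),U(r,s))$, for all signatures and all irreducible admissible representations.

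The method carries the translation of symmetry breaking operators, due to Kobayashi and Speh, over to the oscillator representation. Theta lifting commutes with translation functors except at two \emph{fences}, and each fence can still be crossed in one direction.

Outside the fences, the lift copies the Langlands parameter up to a change of signs. Between them, it adds one column to the two tableaux that classify the representation. We also prove that the smooth full theta lift of an irreducible tempered representation, to a unitary group of at least the same size, is irreducible or zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The polynomials on $\C^n\otimes\C^m$ form a multiplicity-free representation of $U(n)\times U(m)$. If $n\le m$, the partner of a representation of $U(n)$ is found by padding its highest weight with zeros. After a twist by square roots of the determinants, this amounts to appending the string
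\[
\Delta=\{\tfrac{a-1}2,\tfrac{a-3}2,\dots,\tfrac{1-a}2\},\qquad a=m-n,
\]
to the infinitesimal character. The aim of this article is to give an explicit rule of this kind for arbitrary signatures.

For non-compact groups one studies quotients of the oscillator representation $\omega$. Howe \cite{Ho} proved that for an irreducible representation $\pi$ of $U(p,q)$ there is at most one irreducible representation $\theta_{r,s}(\pi)$ of $U(r,s)$ such that $\pi\boxtimes\theta_{r,s}(\pi)$ is a quotient of $\omega$. His theorem leaves two basic problems, see \cite[\S1.2]{At}: to decide when $\theta_{r,s}(\pi)\neq0$, and to identify it.

Both were solved by Kashiwara and Vergne \cite{KaV} when one group is compact, and by Paul \cite{P1,P2} when the sizes differ by at most one. Li \cite{Li} treated sufficiently regular discrete series. For tempered $\pi$, Atobe \cite{At} settled the first problem and Ichino \cite{Ic} the second. In the stable range, Loke and Ma \cite{LM} computed the associated cycles of the lifts of unitary representations. The answer for all irreducible representations is known for complex groups \cite{AB} and for $p$-adic groups \cite{AG,BH}. To our knowledge it has remained open for real unitary groups.

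Our starting point is an idea of Kobayashi and Speh \cite{KS}, see also \cite{HKS}. For the restriction from $GL(n)$ to $GL(n-1)$, they tensor an intertwining operator with the standard representation and project to an infinitesimal character. Nothing is lost in this process unless the parameter crosses one of certain explicit hyperplanes, which they call fences. A branching problem can therefore be solved at a convenient parameter and then transported.

In Section~\ref{sec:transl} we show that the same is true for $\omega$. There are just two fences, at the ends of $\Delta$, and both may be crossed from the outside (Theorem~\ref{thm:fence}).

In Section~\ref{sec:main} we recall the classification of representations and state the main result, Theorem~\ref{thm:main}. It solves both problems for every irreducible admissible $\pi$.

In Section~\ref{sec:noouter} we compute lifts far from the fences and translate them inward. In Section~\ref{sec:inner} we read off the result in terms of tableaux. In Section~\ref{sec:outer} we treat the remaining part of the Langlands parameter by Kudla's method \cite{Ku} and complete the proof. We also obtain there the irreducibility of full lifts of tempered representations (Corollary~\ref{cor:temp}). Such a result was proved in \cite{LM} for unitary representations in the stable range, and in \cite{Mu} for $p$-adic discrete series.

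Section~\ref{sec:ex} contains examples and a comparison with earlier results. Orthogonal-symplectic and quaternionic dual pairs are not treated here.

\medskip
\noindent{\bf Notation:} $a\ge0$ is a fixed integer, $\Delta$ is as above (empty if $a=0$), and $\Lambda=\frac{a-1}2+\Z$. Lie algebras are complexified. The trivial representation of $U(r,s)$ is $\one_{r,s}$, and $\one_{r,s}=0$ if $r<0$ or $s<0$.

\section{Theta Lifts Under Translations}\label{sec:transl}

\subsection{Translation Functors}
Let $N=p+q$. A \emph{module} for $U(p,q)$ will mean $X_0\otimes\det^{(N+a)/2}$, where $X_0$ is a Harish-Chandra module of finite length for $U(p,q)$. Thus we pass to a double cover when $N+a$ is odd. We put $X[\ell]=X\otimes\det^\ell$ for $\ell\in\Z$.

The \emph{entries} of a module are the $N$ coordinates of its infinitesimal character, normalized so that those of the trivial representation are $\frac{N-1}2,\dots,\frac{1-N}2$. Discrete series have their entries in $\Lambda$.

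Let $\Omega=\sum E_{ij}\otimes E_{ji}$. For any $\mathfrak{gl}_N$-module $X$ put
\[
x^+=\Omega+\tfrac N2\ \text{ on }X\otimes\C^N,\qquad x^-=-\Omega-\tfrac N2\ \text{ on }X\otimes(\C^N)^\vee .
\]
For $X$ of finite length and $c\in\Lambda+\frac12$, let $\phi_c^\pm X$ be the generalized $c$-eigenspace of $x^\pm$. The exact functor $\phi_c^+$ is the translation that changes one entry $c-\frac12$ into $c+\frac12$, and $\phi_c^-$ does the opposite. A direct computation shows that under the adjunction
\begin{equation}\label{eq:adj}
\Hom(M\otimes\C^N,X)=\Hom(M,X\otimes(\C^N)^\vee),
\end{equation}
composition with $x^+$ on the source becomes composition with $x^-$ on the target. The same holds with $\C^N$ and its dual, and the two signs, exchanged. In particular $\phi_c^+$ and $\phi_c^-$ are biadjoint.

These functors form an $\mathfrak{sl}_2$-categorification. The verification in \cite[\S7.4]{CR} is for category $\mathcal O$, but the Hecke algebra action is defined on all $\mathfrak{gl}_N$-modules, and the $\mathfrak{sl}_2$ relations in the Grothendieck group follow from coherent continuation. Hence \cite[Prop.~5.20]{CR} gives the following.

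\begin{lemma}\label{lem:CR}
Let $X$ be irreducible, let $\phi=\phi_c^\pm$, and let $k=\varepsilon_c^\pm(X)$ be the largest integer with $\phi^kX\ne0$. Then $\phi^kX$ is a direct sum of $k!$ copies of an irreducible module $\phi^{\max}X$.
\end{lemma}

By adjunction, $X$ embeds in $(\phi_c^\mp)^k\phi^{\max}X$. It follows that $X$ and $\phi^{\max}X$ have the same associated variety.

\subsection{The Oscillator Representation}
Let $V$ and $W$ be Hermitian spaces of signatures $(p,q)$ and $(r,s)$, of dimensions $n$ and $m=n+a$. Choose orthonormal bases $v_i$ and $w_\alpha$, and put $G=U(V)$, $G'=U(W)$. Consider the Weyl algebra with generators $z_{i\alpha},\partial_{i\alpha}$. The Fock module $\omega$ is generated by a vector killed by $\partial_{i\alpha}$ when $v_i$ and $w_\alpha$ have the same sign, and by $z_{i\alpha}$ otherwise. The two Lie algebras act by
\begin{equation}\label{eq:osc}
E_{ij}=\sum_\alpha z_{i\alpha}\partial_{j\alpha}+\tfrac m2\delta_{ij},\qquad
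E'_{\alpha\beta}=\sum_i z_{i\alpha}\partial_{i\beta}+\tfrac n2\delta_{\alpha\beta}.
\end{equation}
Other normalizations of the correspondence differ from this one by contragredients and powers of the determinants.

For a module $X$ of $G$, the \emph{full theta lift} is the space of coinvariants $\Theta(X)=\Theta_{r,s}(X)=(\omega\otimes X^\vee)_{\mathfrak g,K}$. It satisfies
\[
\Hom(\omega,X\boxtimes Y)=\Hom(\Theta(X),Y).
\]
The functor $\Theta$ is right exact in $X^\vee$. By \cite{Ho}, $\Theta(X)$ has finite length. If $\pi$ is irreducible, $\Theta(\pi)$ is zero or has a unique irreducible quotient $\theta(\pi)$, and a non-zero $\theta(\pi)$ determines $\pi$.

\subsection{The Two Fences}

\begin{theorem}[Translation of Theta Lifts]\label{thm:fence}
For every module $X$ of $G$,
\[
\Theta(\phi_c^-X)\simeq\phi_c^-\Theta(X)\ \text{ if }c\ne-\tfrac a2,\qquad
\Theta(\phi_c^+X)\simeq\phi_c^+\Theta(X)\ \text{ if }c\ne\tfrac a2 .
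\]
\end{theorem}

We call $c=\pm\frac a2$ the \emph{fences}. The theorem allows every move of an entry except a move out of $\Delta$. For $a=0$ the two fences coincide, and no entry may cross $0$.

\begin{proof}
Define maps $R\colon\omega\otimes V\to\omega\otimes W^\vee$ and $R'\colon\omega\otimes W^\vee\to\omega\otimes V$ by
\[
R(f\otimes v_i)=\sum_\alpha z_{i\alpha}f\otimes w_\alpha^\vee,\qquad
R'(f\otimes w_\alpha^\vee)=\sum_i\partial_{i\alpha}f\otimes v_i .
\]
They are equivariant for both groups, because the $z_{i\alpha}$ span a copy of $V\otimes W$ and the $\partial_{i\alpha}$ span its dual. By \eqref{eq:osc},
\[
R'R=\Omega+\tfrac m2=x^++\tfrac a2,\qquad RR'=-\Omega'-\tfrac n2=x^-+\tfrac a2 .
\]
Let $Y$ be a module for $G'$. Composition with $R$ and $R'$ gives maps in both directions between
\begin{align*}
\Hom(\omega\otimes V,X\boxtimes Y)&=\Hom(\Theta(X\otimes V^\vee),Y),\\
\Hom(\omega\otimes W^\vee,X\boxtimes Y)&=\Hom(\Theta(X),Y\otimes W).
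\end{align*}
By \eqref{eq:adj}, the two composites are induced by $x^-+\frac a2$ on $X\otimes V^\vee$ and by $x^++\frac a2$ on $Y\otimes W$. So if $c\ne-\frac a2$, the generalized $c$-eigenspaces are isomorphic:
\[
\Hom(\Theta(\phi_c^-X),Y)\simeq\Hom(\Theta(X),\phi_c^+Y)=\Hom(\phi_c^-\Theta(X),Y).
\]
This is natural in $Y$, and the first assertion follows.

For the second, use $f\otimes v_i^\vee\mapsto\sum_\alpha\partial_{i\alpha}f\otimes w_\alpha$ and $f\otimes w_\alpha\mapsto\sum_iz_{i\alpha}f\otimes v_i^\vee$. Their composites are $x^--\frac a2$ and $x^+-\frac a2$.
\end{proof}

\begin{corollary}\label{cor:step}
Let $\pi$ be irreducible, and suppose that $\Theta(\pi)$ is irreducible or zero. Let $\phi=\phi_c^\pm$ be allowed by Theorem~\ref{thm:fence}, and put $k=\varepsilon_c^\pm(\pi)$.
\begin{enumerate}
\item $\Theta(\phi^{\max}\pi)$ is irreducible or zero, and $\phi^k\Theta(\pi)$ is the sum of $k!$ copies of it.
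\item If $c$ is not a fence and $\Theta(\pi)\neq0$, then $\varepsilon_c^\pm(\Theta(\pi))=k$ and $\Theta(\phi^{\max}\pi)=\phi^{\max}\Theta(\pi)$.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $\phi^k\Theta(\pi)=\Theta(\phi^k\pi)$ and $\phi^{k+1}\Theta(\pi)=0$, so Lemma~\ref{lem:CR} gives (1). In (2), the embedding of $\pi$ in $(\phi_c^\mp)^k\phi^{\max}\pi$ makes $\Theta(\pi)$ a quotient of $(\phi_c^\mp)^k\Theta(\phi^{\max}\pi)$. Hence $\Theta(\phi^{\max}\pi)\ne0$.
\end{proof}

\section{Parameters for $U(p,q)$ and the Main Theorem}\label{sec:main}

\subsection{Langlands Parameters}
For $A,B\in\C$ with $A+B\in\Z$, let $\chi_{A,B}(t)=t^A\bar t^{-B}$, a character of $\C^\times$. We write $\chi\rtimes X$ for normalized induction from the stabilizer of an isotropic line, and $\times$ for iterated induction.

An \emph{arc} is such a pair $(A,B)$ whose \emph{length} $\operatorname{Re}(A-B)$ is non-negative, the pairs with $A=B\in\Lambda$ being excluded. Arcs of length zero are taken up to exchange of $A$ and $B$. A non-zero limit of discrete series $\delta$ is given by a weakly decreasing sequence of \emph{points} in $\Lambda$. Each point carries a sign, there are $p$ plus signs and $q$ minus signs if the group is $U(p,q)$, and signs alternate along equal points. Discrete series are included.

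By the Langlands classification in the form of \cite{KZ}, see also \cite{P1}, each irreducible module is the unique irreducible quotient of a standard module
\[
\chi_{A_1,B_1}\times\dots\times\chi_{A_k,B_k}\rtimes\delta,
\]
where the arcs are listed by decreasing length. It occurs there with multiplicity one. It is also the unique irreducible submodule of the module obtained by exchanging each $A_i$ with $B_i$. The arcs and the signed points form its \emph{parameter}.

For example, if $r+s=a$, then $\one_{r,s}$ has the arcs $(\frac{a-1}2-i,\frac{1-a}2+i)$ for $0\le i<\min(r,s)$. Its other entries are points with the sign of $r-s$.

We need the standard description of the leading term of a Jacquet module. Let $\mathfrak n$ be the nilradical of the stabilizer of an isotropic line.

\begin{lemma}\label{lem:lead}
Let $\Pi$ be irreducible and let $(A,B)$ be an arc of positive length. Suppose that all arcs of $\Pi$, apart from at most one copy of $(A,B)$, are strictly shorter. Consider the generalized $\chi_{B,A}$-eigenspace of the normalized Jacquet module $\Pi/\mathfrak n\Pi$. It is zero if $(A,B)$ is not an arc of $\Pi$. Otherwise it is the irreducible module obtained by deleting this arc.
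\end{lemma}

\begin{proof}
The first case is Langlands' bound on exponents. In the second, $\chi_{B,A}$ is a leading exponent. By \cite{HS}, higher $\mathfrak n$-homology vanishes at such an exponent. So the functor in question is exact on the modules involved, and it is computed by the character. It takes the standard module of $\Pi$ and its dual version to those of the smaller parameter. Since $\Pi$ is the image of the map between these two modules, the assertion follows.
\end{proof}

\subsection{Cohomological Induction}
Let $Z_i$ be a module for $U(V_i)$. We write $Z_1\circ\dots\circ Z_l$ for the Euler characteristic of cohomological induction to $U(\bigoplus V_i)$, with nilradical $\mathfrak u=\bigoplus_{i<j}\Hom(V_j,V_i)$. It is normalized so that the entries are concatenated and the middle degree counts positively. We use the following facts from \cite{KnV,Vo}.

The product $\circ$ is associative. In the Grothendieck group, $\phi_c^\pm$ acts on it by the Leibniz rule. Suppose that the $Z_i$ are irreducible with entries in $\Lambda$, and that all entries of $Z_i$ exceed all entries of $Z_j$ for $i<j$. This is the \emph{good range}. Then $Z_1\circ\dots\circ Z_l$ is irreducible, and its parameter is the union of the parameters of the $Z_i$. Moreover, see \cite[\S5]{Tr},
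\begin{equation}\label{eq:AV}
\AV(Z_1\circ\dots\circ Z_l)=K_\C\cdot\Bigl(\bigoplus\AV(Z_i)+\mathfrak u\cap\mathfrak p\Bigr).
\end{equation}
Here a linear form $\xi$ on $\mathfrak{gl}_N$ is identified with the matrix $(\xi(E_{ij}))$.

For $r+s=a$ we also note that
\begin{equation}\label{eq:triv}
\phi_c^-\one_{r,s}=0\ \text{ if }c\neq-\tfrac a2,\qquad \phi_c^+\one_{r,s}=0\ \text{ if }c\ne\tfrac a2.
\end{equation}

\subsection{Tableaux}\label{subsec:tab}
Let $X$ be irreducible with entries in $\Lambda$. Its annihilator is that of a simple highest weight module whose $\rho$-shifted highest weight is a word $w$ in these entries. Let $P(X)$ be the semistandard tableau obtained from $w$ by Robinson--Schensted insertion. By Joseph's theorem it depends only on $X$, see \cite{Br}. A finite-dimensional module has a single column.

The variety $\AV(X)$ is the closure of one $K_\C$-orbit of nilpotent operators $y$ exchanging the positive and negative parts of $V$. We record this orbit by a signed Young diagram $\cO(X)$. Each row lists the signs along a Jordan chain $v,yv,y^2v,\dots$, so the first column gives the signature of $V/yV$.

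By Barbasch and Vogan \cite{BV}, see \cite[\S6]{Tr} for singular infinitesimal characters, the map $X\mapsto(P(X),\cO(X))$ is a bijection onto the pairs of equal shape with $\cO$ of signature $(p,q)$. Explicit algorithms pass between such pairs and Langlands parameters \cite{Ga,Tr2}.

The annihilator of $\phi_c^-X$ depends only on that of $X$. So the rule for highest weight modules \cite[Chap.~4]{BK} applies to $X$. Take any word with tableau $P(X)$. Regard the letters $c+\frac12$ as opening brackets and the letters $c-\frac12$ as closing brackets. Then $\varepsilon_c^-(X)$ is the number of unmatched letters $c+\frac12$. Lowering all of them gives a word for $(\phi_c^-)^{\max}X$.

\subsection{The Theta Correspondence}

\begin{definition}
An arc or a point is \emph{inner} if all its entries lie in $\Delta$, and \emph{outer} otherwise. For an irreducible $\pi$, let $\pi_\inn$ be the irreducible module whose parameter consists of the inner arcs and inner points of $\pi$. Let $\delta_+$ and $\delta_-$ be the limits of discrete series formed by the outer points that are positive and negative, respectively. Let $\delta_-^\flat$ be $\delta_-$ with all signs reversed.
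\end{definition}

Suppose that $\pi$ has $k$ outer arcs, and that $\pi_\inn$ and $\delta_\pm$ are modules for $U(p_0,q_0)$ and $U(p_\pm,q_\pm)$. Let $\kappa_\pm$ be the number of rows of $\cO(\pi_\inn)$ that begin with the sign $\pm$. Put
\[
r_0=r-k-p_+-q_-,\qquad s_0=s-k-q_+-p_- .
\]

\begin{theorem}[Theta Correspondence for Unitary Groups]\label{thm:main}
Let $\pi$ be any irreducible module for $U(p,q)$, and let $r+s=p+q+a$.
\begin{enumerate}
\item $\theta_{r,s}(\pi)\neq0$ if and only if
\begin{equation}\label{eq:crit}
r_0\ge p_0+\kappa_-\quad\text{and}\quad s_0\ge q_0+\kappa_+ .
\end{equation}
\item In that case, the parameter of $\theta_{r,s}(\pi)$ is the union of the outer arcs of $\pi$, the points of $\delta_+$ and of $\delta_-^\flat$, and the parameter of the following irreducible module $\Pi_\inn$ for $U(r_0,s_0)$. The tableau $P(\Pi_\inn)$ is $P(\pi_\inn)$ with $\Delta$ attached as a new first column. The diagram $\cO(\Pi_\inn)$ is the unique one of signature $(r_0,s_0)$ that gives $\cO(\pi_\inn)$ when its first column is deleted.
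\end{enumerate}
\end{theorem}

Condition \eqref{eq:crit} says exactly that this signed diagram exists. Read backwards, the theorem also gives all lifts to smaller groups.

\begin{corollary}
An irreducible module $\Pi$ for $U(r,s)$ has a non-zero lift to some $U(p,q)$ with $p+q=r+s-a$ if and only if the tableau of its inner part has $a$ rows. The signature $(p,q)$ is then unique. The lift is obtained by deleting the first columns of the tableau and the signed diagram of the inner part, and reversing the signs of the negative outer points.
\end{corollary}

Indeed, a tableau with $a$ rows and entries in $\Delta$ has $\Delta$ as its first column.

\section{Representations Without Outer Arcs}\label{sec:noouter}

A module without outer arcs has the form $\pi=\delta_+\circ\pi_\inn\circ\delta_-$. In this section $k=0$, and we put $r'=r_0-p_0$ and $s'=s_0-q_0$, so that $r'+s'=a$.

\begin{theorem}\label{thm:noouter}
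If $\pi$ has no outer arcs, then $\Theta_{r,s}(\pi)$ is irreducible or zero, and
\[
\Theta_{r,s}(\pi)=\delta_+\circ\Theta_{r_0,s_0}(\pi_\inn)\circ\delta_-^\flat .
\]
The right-hand side is understood to be zero if $r_0<0$ or $s_0<0$.
\end{theorem}

We first prove a statement far from the fences. Let $Z$ run over the irreducible modules for $U(p_0,q_0)$ with the same entries as $\pi_\inn$. For a large integer $\ell$, put
\begin{align*}
\pi_Z&=\delta_+[2\ell]\circ Z[\ell]\circ\delta_-[-\ell],\\
\Pi_{Z,j}&=\delta_+[2\ell]\circ Z[\ell]\circ\one_{r'+j,s'+j}\circ\delta_-^\flat[-\ell].
\end{align*}

\begin{proposition}\label{prop:far}
For $\ell$ large, $\Theta_{r,s}(\pi_Z)=\Pi_{Z,0}$ for all $Z$.
\end{proposition}

\subsection{Known Results}
We use three inputs.

(a) \emph{Discrete series.} Let $d_+$ and $d_-$ be discrete series with entries greater than $\frac a2$ and less than $-\frac a2$, respectively. Then $\theta_{r,s}(d_+\circ d_-)=d_+\circ\one\circ d_-^\flat$, provided that the signature left over for $\one$ is non-negative \cite{Li,At,Ic}.

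(b) \emph{The stable range.} If $\min(r,s)>n$, then $\Theta(\pi)=\theta(\pi)$ for unitary $\pi$ \cite[Thm.~A]{LM}. In this range $\Theta$ is also exact. To see this, write $\omega$ as the tensor product of the Fock modules for $U(r,0)$ and $U(0,s)$. These are direct sums of full generalized Verma modules for $G$, induced from two opposite parabolic subalgebras with Levi part $\mathfrak k$ \cite{KaV}. So $\omega$ is a direct sum of projective modules $U(\mathfrak g)\otimes_{U(\mathfrak k)}\mu$.

(c) \emph{Persistence.} The Fock module for $U(r+1,s+1)$ is the tensor product of $\omega$ with a space of polynomials times a Gaussian on $V$. Evaluation at $0\in V$ maps it onto $\omega$. This map kills the action of $\mathfrak n$, and $\C^\times$ acts on the quotient by $|t|^n$. The square root of the modulus character is $|t|^{m+1}$. Hence $\Theta_{r,s}(X)$ is a quotient of the normalized Jacquet module of $\Theta_{r+1,s+1}(X)$, on which $\C^\times$ acts by $\chi_{B,A}$ with $(A,B)=(\frac{a+1}2,-\frac{a+1}2)$.

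\subsection{Lifts Far From the Fences}

\begin{lemma}\label{lem:span}
At any infinitesimal character with entries in $\Lambda$, the Grothendieck group of a unitary group is spanned by modules $Td$, where $d$ is a discrete series and $T$ is a product of functors $\phi_c^\pm$.
\end{lemma}

\begin{proof}
At a regular infinitesimal character, standard modules correspond to the ways of joining some entries by arcs and giving signs to the others. The Hecht--Schmid identity replaces two adjacent opposite signs by an arc. Reflection in a complex simple root moves the end of an arc past its neighbor \cite[Chap.~8]{Vo}. So the discrete series generate the coherent continuation representation. Wall-crossing functors and translations to walls are products of the $\phi_c^\pm$, and translation to a wall is surjective on Grothendieck groups.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:far}]
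Choose $j_0\ge 0$ with $\min(r,s)+j_0>n$, and write $\Theta_j=\Theta_{r+j,s+j}$. By Lemma~\ref{lem:span}, choose finitely many modules $T_id_i$ whose classes $\sum_Zm_{iZ}Z$ span the same group as the $Z$. Choose also discrete series $d_\pm$ that translate to $\delta_\pm$. Put
\begin{align*}
D_i&=d_+[2\ell]\circ d_i[\ell]\circ d_-[-\ell],\\
D_{i,j}'&=d_+[2\ell]\circ d_i[\ell]\circ\one_{r'+j,s'+j}\circ d_-^\flat[-\ell].
\end{align*}
Take $\ell$ so large that the three groups of entries, and all moves applied to them, stay apart from each other and from the fences for $0\le j\le j_0$. The Leibniz rule gives a product $\widetilde T_i$ of translation functors with
\[
\widetilde T_iD_i=\sum_Zm_{iZ}\pi_Z,\qquad \widetilde T_iD'_{i,j}=\sum_Zm_{iZ}\Pi_{Z,j}
\]
in the Grothendieck groups. By Theorem~\ref{thm:fence}, $\widetilde T_i$ commutes with $\Theta_j$.

We prove by descending induction on $j$ that
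\begin{equation}\label{eq:ind}
\Theta_j(D_i)=D'_{i,j}\quad\text{and}\quad\Theta_j(\pi_Z)=\Pi_{Z,j}.
\end{equation}
For $j=j_0$, the first equality follows from (a) and (b). Exactness then gives $\sum m_{iZ}\Theta_j(\pi_Z)=\sum m_{iZ}\Pi_{Z,j}$ for all $i$. The second equality follows because the vectors $(m_{iZ})_Z$ span.

Assume \eqref{eq:ind} for $j+1$, where $j\ge0$. The arcs of $Z$ have length at most $a-1$. The arc appearing in (c) has length $a+2j+1$. It is the longest arc of $\one_{r'+j+1,s'+j+1}$ when $r'+j$ and $s'+j$ are non-negative, and it does not occur otherwise. By (c) and Lemma~\ref{lem:lead}, $\Theta_j(\pi_Z)$ is a quotient of $\Pi_{Z,j}$, and $\Theta_j(D_i)$ is a quotient of $D'_{i,j}$. Now (a) gives $\Theta_j(D_i)=D'_{i,j}$.

By right exactness, the multiplicities of irreducible constituents satisfy
\[
\sum_Zm_{iZ}\Pi_{Z,j}=\Theta_j(\widetilde T_iD_i)\le\sum_Zm_{iZ}\Theta_j(\pi_Z)\le\sum_Zm_{iZ}\Pi_{Z,j}.
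\]
So equality holds throughout. Each $Z$ has $m_{iZ}>0$ for some $i$, and \eqref{eq:ind} follows.
\end{proof}

\subsection{Crossing the Fences}\label{subsec:cross}

\begin{proof}[Proof of Theorem~\ref{thm:noouter}]
Take $Z=\pi_\inn$. We return from $\pi_Z$ to $\pi$ by \emph{elementary moves}. Such a move takes all entries with a given value, say $h$ of them, to an adjacent value that is not an entry of the module. It is effected by $(\phi_c^\pm)^{\max}$ with $\varepsilon_c^\pm=h$. It is an ordinary translation within a facet, so it only relabels the parameter.

To lower $Z[\ell]$ by one, we lower each of its values in turn, beginning with the smallest. We do this $\ell$ times. We then lower $\delta_+[2\ell]$ to $\delta_+$ and raise $\delta_-[-\ell]$ to $\delta_-$ in the same way. Only functors $\phi_c^-$ with $c>-\frac a2$ and $\phi_c^+$ with $c<-\frac a2$ occur. All of them are allowed by Theorem~\ref{thm:fence}.

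By Proposition~\ref{prop:far} and Corollary~\ref{cor:step}(1), the full lift is irreducible or zero at every stage. By the Leibniz rule and \eqref{eq:triv}, its class at the end is
\[
\delta_+\circ\pi_\inn\circ\one_{r',s'}\circ\delta_-^\flat .
\]
The special case without outer points gives $\Theta_{r_0,s_0}(\pi_\inn)=\pi_\inn\circ\one_{r',s'}$. This module has its entries in $\Delta$, so the remaining product is in the good range.
\end{proof}

\section{A Non-Vanishing Theorem Between the Fences}\label{sec:inner}

\begin{theorem}\label{thm:inner}
Theorem~\ref{thm:main} holds when all entries of $\pi$ lie in $\Delta$.
\end{theorem}

\begin{proof}
Here $\pi=\pi_\inn$, and we may assume $a\geq1$. If $r<p$ or $s<q$, then $\Theta(\pi)=0$ by Section~\ref{subsec:cross}, and \eqref{eq:crit} fails. Otherwise put $\widetilde\Pi=\pi[\ell]\circ\one_{r-p,s-q}$. By Section~\ref{subsec:cross}, $\Theta(\pi)$ is obtained from $\widetilde\Pi$ by a sequence of steps $(\phi_c^-)^h$ with $c>-\frac a2$. Each non-zero step preserves the associated variety.

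\emph{Step 1: the diagram of $\widetilde\Pi$.} Write $W=V\oplus V'$, with $V'$ of signature $(r-p,s-q)$. By \eqref{eq:AV}, $\cO(\widetilde\Pi)$ is the orbit of an operator $y'\colon W\to V\subset W$. Its restriction $y$ to $V$ lies in $\cO(\pi)$, and its restriction to $V'$ is a generic sign-reversing map into $V$.

The number of rows of $\cO(\widetilde\Pi)$ is $m-\operatorname{rank}y'\ge a$. Equality holds exactly when $V'$ maps onto $V/yV$. Since $V/yV$ has signature $(\kappa_+,\kappa_-)$, this is condition \eqref{eq:crit}. In that case $y'W=V$, so deleting the first column of $\cO(\widetilde\Pi)$ gives $\cO(\pi)$.

\emph{Step 2: necessity.} If $\Theta(\pi)\ne0$, its tableau has entries in $\Delta$, so it has at most $a$ rows. It has the same shape as $\cO(\widetilde\Pi)$. By Step 1, \eqref{eq:crit} holds and $\cO(\Theta(\pi))$ is as asserted.

\emph{Step 3: sufficiency.} Assume \eqref{eq:crit}, so that $P(\widetilde\Pi)$ has $a$ rows. Its smallest entries are the elements of $\Delta$, each occurring once. They form a column, because $\phi_c^-\widetilde\Pi=0$ for $|c|<\frac a2$. So $\widetilde\Pi$ has a word $\Delta w$, in which $\Delta$ is written in decreasing order and $w$ consists of the entries of $\pi[\ell]$.

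Consider a step $(\phi_c^-)^h$ applied to a module with such a word. At this step $w$ contains $h$ letters $c+\frac12$ and no letter $c-\frac12$. If $|c|<\frac a2$, the two relevant letters of $\Delta$ match each other. If $c=\frac a2$, the only relevant letter of $\Delta$ is a closing bracket that precedes $w$. If $c>\frac a2$, there are none. In each case the $h$ letters of $w$ are unmatched. So the step is non-zero, and the new word again has the form $\Delta w'$. Hence $\Theta(\pi)\neq0$.

\emph{Step 4: the tableau.} Apply the operators $(\phi_c^-)^{\max}$ with $|c|<\frac a2$ to $\pi$ repeatedly, until all the numbers $\varepsilon_c^-$ vanish, and record these numbers along the way. By Corollary~\ref{cor:step}(2), the same sequence applied to $\Theta(\pi)$ gives the same record and also ends with all $\varepsilon_c^-=0$. By the bracket rule, so does the tableau obtained from $P(\pi)$ by attaching the column $\Delta$. This tableau has the same content as $P(\Theta(\pi))$.

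A tableau with entries in $\Delta$ is determined by its content and its record. Indeed, in the final tableau the $i$-th row is filled with the $i$-th smallest element of $\Delta$, so it is determined by its content. Each step can be reversed once $\varepsilon_c^-$ is known.
\end{proof}

\section{Outer Arcs}\label{sec:outer}

In this section we use Casselman--Wallach globalizations, denoted by the same letters, and the smooth oscillator representation $\omega^\infty$. Let $\Theta^\infty(X)$ be the maximal Hausdorff $G$-coinvariant quotient of $\omega^\infty\widehat\otimes X^\vee$. Its dual is the space of continuous $G$-maps $\omega^\infty\to X$. Its Harish-Chandra module is a quotient of $\Theta(X)$. By Bao and Sun \cite{BS}, for irreducible $\pi$ it is non-zero whenever $\Theta(\pi)$ is. So the algebraic and the smooth correspondences agree.

\subsection{Parabolic Induction}
The next lemma is an archimedean form of Kudla's computation \cite{Ku}. The integral in its proof is the one used for the induction principle in \cite{AB,P1}.

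\begin{lemma}\label{lem:kudla}
Let $X$ be a module for $U(p-1,q-1)$, and let $\operatorname{Re}(A-B)\ge0$. Then
\[
\Theta^\infty_{r,s}(\chi_{B,A}\rtimes X)\simeq\chi_{A,B}\rtimes\Theta^\infty_{r-1,s-1}(X),
\]
where the right-hand side is zero if $rs=0$.
\end{lemma}

\begin{proof}
Let $Q=(\C^\times\times U(V_1))N$ be the stabilizer of an isotropic line in $V$. In the mixed model, $\omega^\infty$ is the space of Schwartz functions $\varphi$ on $W$ with values in $\omega^\infty_{V_1,W}$. An element $t\in\C^\times$ acts by $|t|^m\varphi(\bar tw)$. The center of $N$ acts by multiplication by the functions $e^{i\tau\langle w,w\rangle}$, $\tau\in\mathbb R$. The rest of $N$ acts at the point $w$ through the Heisenberg operators attached to $V_1\otimes w$.

By Frobenius reciprocity, the dual of the left-hand side consists of the continuous $U(V_1)$-maps $F\colon\omega^\infty\to X$ that are $N$-invariant and transform under $\C^\times$ by $\chi_{B,A}(t)|t|^{n-1}$. We regard $F$ as a distribution on $W$.

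If $F$ is supported at the origin, then $F=0$. Indeed, $t>0$ acts on derivatives of the delta function by the characters $t^{m+j}$, $j\geq0$, whereas $\operatorname{Re}(B-A)+n-1<m$. Invariance under the center of $N$ gives $\langle w,w\rangle F=0$. This settles the case $rs=0$.

Otherwise fix a null vector $e\ne0$ in $W$, and put $W_1=e^\perp/\C e$. We have $\omega^\infty_{V_1,W}=\mathcal S(V_1)\widehat\otimes\omega^\infty_{V_1,W_1}$. Here the Lie algebra of $V_1\otimes e$ acts by multiplication by the real linear coordinates of $V_1$. So the map to its coinvariants is the evaluation $\mathrm{ev}$ at $0\in V_1$. Put
\[
\Phi(\varphi)(g')=\int_{\C^\times}\mathrm{ev}\bigl((g'\varphi)(\bar te)\bigr)\,|t|^{a+1}\chi_{B,A}(t)^{-1}\,d^\times t\qquad(g'\in G').
\]
The integral converges because $a+1+\operatorname{Re}(A-B)>0$. A change of variables shows that $\Phi$ is a $G'$-map into $\chi_{A,B}\rtimes\omega^\infty_{V_1,W_1}$, and that it transforms under $Q$ in the required way. It is surjective, already on functions with compact support in $W\setminus\{0\}$.

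Conversely, let $F$ be given, and restrict it to such functions. On $W\setminus\{0\}$ the form $\langle w,w\rangle$ is a submersion, so $F(\varphi)$ depends only on the restriction of $\varphi$ to the null cone. The non-zero null vectors form one $G'$-orbit. Trivializing locally along this orbit, we see from $N$-invariance that $F$ factors through the pointwise evaluation maps. By its $\C^\times$-equivariance it then factors through $\Phi$, say as $F_1\circ\Phi$. Now $F-F_1\circ\Phi$ is supported at the origin, so it vanishes.

Thus $F_1\mapsto F_1\circ\Phi$ is a $G'$-equivariant bijection between the duals of the two sides. Passing to $K'$-finite vectors proves the lemma.
\end{proof}

\begin{lemma}\label{lem:order}
Let $(A_i,B_i)$, $1\le i\le k$, be outer arcs listed by decreasing length, and let $\sigma$ be irreducible without outer arcs. Let $\Sigma$ be the irreducible module obtained by adding these arcs to the parameter of $\sigma$. Then $\Sigma$ is the unique irreducible quotient of
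\[
I(\sigma)=\chi_{A_1,B_1}\times\dots\times\chi_{A_k,B_k}\rtimes\sigma,
\]
and it occurs there once. It is the unique irreducible submodule of the module $I^-(\sigma)$ obtained by exchanging each $A_i$ with $B_i$.
\end{lemma}

\begin{proof}
Replace $\sigma$ by its standard module. To reach the standard module of $\Sigma$, we must move some inner arcs $(A',B')$ past strictly shorter outer arcs $(A,B)$. The representation $\chi_{A,B}\times\chi_{A',B'}$ of $GL(2,\C)$ is reducible only if $A'-A$ and $B-B'$ are non-zero integers of the same sign. Comparison of lengths would make both positive. Then $B'<B\le A<A'$, and $(A,B)$ would be inner. So this representation is irreducible, and its two factors may be exchanged. The argument for $I^-(\sigma)$ is the same.
\end{proof}

\subsection{Completion of the Proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\pi^\circ$ be obtained from $\pi$ by deleting its $k$ outer arcs, and put $\Pi^\circ=\Theta_{r-k,s-k}(\pi^\circ)$. We take $\Pi^\circ=0$ if $k>\min(r,s)$. By Theorems~\ref{thm:noouter} and~\ref{thm:inner}, $\Pi^\circ$ is non-zero exactly when \eqref{eq:crit} holds. It is then the irreducible module $\delta_+\circ\Pi_\inn\circ\delta_-^\flat$, which has no outer arcs.

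Form $I$ and $I^-$ with the outer arcs of $\pi$. Lemma~\ref{lem:kudla} gives
\begin{equation}\label{eq:strip}
\Theta^\infty_{r,s}(I^-(\pi^\circ))\simeq I(\Pi^\circ).
\end{equation}
By Lemma~\ref{lem:order}, $\pi$ embeds in $I^-(\pi^\circ)$. So $\Theta^\infty(\pi)$ is a quotient of $I(\Pi^\circ)$. Therefore, if $\theta(\pi)\neq0$, then \eqref{eq:crit} holds and $\theta(\pi)$ is the unique irreducible quotient $\Pi$ of $I(\Pi^\circ)$. This proves (2), and the necessity in (1), for every $\pi$.

Conversely, assume \eqref{eq:crit}. By \eqref{eq:strip} there is a non-zero map $\omega\to I^-(\pi^\circ)\boxtimes\Pi$. Hence $\Pi=\theta(\sigma)$ for some irreducible constituent $\sigma$ of $I^-(\pi^\circ)$. We apply to $\sigma$ what has just been proved. Its outer arcs are those of $\Pi$, which are those of $\pi$, and $\theta(\sigma^\circ)=\Pi^\circ=\theta(\pi^\circ)$. Howe duality gives $\sigma^\circ=\pi^\circ$. So $\sigma=\pi$.
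\end{proof}

\begin{corollary}[Full Lifts of Tempered Representations]\label{cor:temp}
If $\pi$ is irreducible and tempered and $r+s\ge p+q$, then $\Theta^\infty_{r,s}(\pi)$ is irreducible or zero.
\end{corollary}

\begin{proof}
All arcs of $\pi$ have length zero, so $\pi=I^-(\pi^\circ)$ and $\Theta^\infty(\pi)\simeq I(\Pi^\circ)$. Suppose this is non-zero. Apply Lemma~\ref{lem:order} to the arcs $(A_i,B_i)$ and to the equivalent arcs $(B_i,A_i)$. It shows that $\Pi$ is both the unique irreducible quotient and the unique irreducible submodule of $I(\Pi^\circ)$. Since $\Pi$ occurs once, $I(\Pi^\circ)=\Pi$.
\end{proof}

\section{Remarks and Examples}\label{sec:ex}

\subsection{Comparison With Known Cases}
For $a=0$ there is no inner part, and \eqref{eq:crit} says that $r_0=s_0=0$. So each $\pi$ lifts to exactly one signature, and the lift only reverses the signs of the negative points. This is Paul's theorem \cite{P1}. For $s=0$, condition \eqref{eq:crit} says that $\pi$ has no arcs and no inner points, that its positive points have sign $+$, and that its negative points have sign $-$. These are the holomorphic representations found in \cite{KaV}.

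\begin{example}
Consider the discrete series of $U(4,5)$ with points
\[
6^+,\ 5^+,\ 4^+,\ 3^-,\ 1^-,\ 0^-,\ (-3)^-,\ (-7)^-,\ (-8)^+ .
\]
Let $(r,s)=(5+2t+l,\,3+l)$ with $t\geq1$ and $l\ge0$. Then $\Delta$ consists of the integers of absolute value less than $t+l$. Condition \eqref{eq:crit} becomes $l\ge1$ if $t+l\le3$, $l\ge2$ if $4\le t+l\le7$, and $l\ge3$ if $t+l\ge8$. This agrees with the computation in \cite[\S1.2]{At}.
\end{example}

\subsection{The Fences Cannot Be Removed}

\begin{example}
Let $a\geq1$, $G=U(1,0)$ and $G'=U(0,a+1)$. The character with entry $\frac{1-a}2$ has zero lift. Its translate under $\phi^-_{-a/2}$ has a non-zero lift. So the restriction on $c$ in Theorem~\ref{thm:fence} is necessary.
\end{example}

\subsection{A Non-Tempered Family}

\begin{example}
Let $\pi$ be the finite-dimensional module for $U(1,1)$ with entries $A>B$ in $\Lambda$. Its parameter is the single arc $(A,B)$.

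If $A$ or $B$ lies outside $\Delta$, then $\theta_{r,s}(\pi)\ne0$ exactly when $r,s\ge1$. The lift is obtained by adding this arc to the parameter of $\one_{r-1,s-1}$.

If $A,B\in\Delta$, then $\kappa_+=\kappa_-=1$, and the lift is non-zero exactly when $r,s\ge2$. Its tableau has the two columns $\Delta$ and $\{B,A\}$. Its signed diagram has the two rows $+-$ and $-+$, and all other rows have length one.

Finally, let $r,s\geq2$, $A>\frac a2$ and $B<-\frac a2$. Then $\theta(\pi)$ is finite-dimensional, so it is killed by the translation that moves $A$ and $B$ into $\Delta$. By Theorem~\ref{thm:fence} and the previous case, $\Theta(\pi)$ is not killed by it. Hence $\Theta(\pi)$ is reducible, and the irreducibility in Theorem~\ref{thm:noouter} does not extend to all modules with outer arcs.
\end{example}

\end{document}
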